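\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prp}[lem]{Proposition}
\newtheorem{cly}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\def\Eb{\mathbb{E}}\def\Pb{\mathbb{P}}\def\Rb{\mathbb{R}}\def\Zb{\mathbb{Z}}\def\Ab{\mathbb{A}}
\def\Et{\mathbf{E}}\def\Pt{\mathbf{P}}\def\Qt{\mathbf{Q}}
\def\Cc{\mathcal{C}}\def\Dc{\mathcal{D}}\def\Ec{\mathcal{E}}\def\Kc{\mathcal{K}}
\def\Mc{\mathcal{M}}\def\Oc{\mathcal{O}}\def\Sc{\mathcal{S}}\def\Zc{\mathcal{Z}}
\def\m{\mathfrak{m}}\def\ind{\mathbf{1}}\def\eps{\varepsilon}\def\d{\mathrm{d}}
\def\lra{\leftrightarrow}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\diam}{diam}

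\title{Universality and exponential decay for the continuum\\ random field Ising model in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct the continuum random field Ising model of Bowditch and Sun in the whole plane. We show that for a field of strength $\lambda$ and mean $h$ its correlations decay exponentially, at a rate of exact order $\lambda^{8/7}+|h|^{8/15}$. We also determine its domain of attraction. The critical Ising model on $a\Zb^2$ in an arbitrary i.i.d.\ field $\xi^a$ has a non-degenerate scaling limit if and only if $a^{-7/4}\Var(\tanh\xi^a)$ and $a^{-15/8}\Eb[\tanh\xi^a]$ converge, and the limit is then always this model. Both results rest on a two-sided estimate for the correlation length on the lattice that is uniform in the law of the field.
\end{abstract}

\tableofcontents

\section{Introduction}

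The random field Ising model (RFIM) is the standard example of a phase transition that is changed by weak disorder. Following a prediction of Imry and Ma \cite{IM}, Aizenman and Wehr \cite{AW} showed that in two dimensions a random field removes the first order transition. For Gaussian fields the influence of the boundary is now known to decay exponentially at every temperature \cite{DX,AHP}.

At the critical temperature, the relevance of disorder can also be seen by sending its strength to zero together with the lattice spacing. Caravenna, Sun and Zygouras \cite{CSZ} found the limit of the partition function in this regime, and Bowditch and Sun \cite{BS} constructed the limiting law of the magnetisation field. Their theorem concerns a bounded simply connected domain with $+$ boundary condition, $C^1$ coefficients, and disorder with exponential moments. They asked whether the continuum model has exponentially decaying correlations, and how it depends on the mean and the strength of the field. They noted that the second question was open on the lattice too.

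Here we extend the construction to the whole plane and to general boundary conditions, replace the moment assumption by a condition that is necessary and sufficient, and answer both questions up to multiplicative constants. We start with the definitions.

\paragraph*{The lattice model}
We write $|\cdot|$ for the maximum norm, $|\cdot|_2$ for the Euclidean norm, $\Lambda_n(x)=\{y\in\Zb^2:|y-x|\le n\}$ and $\Lambda_n=\Lambda_n(0)$. Let $V\subset\Zb^2$ be finite, with external vertex boundary $\partial V$. Given a boundary condition $\zeta\in[-1,1]^{\partial V}$ and a field $\xi\in\Rb^V$, let
\[
\Pt^\zeta_{V,\xi}(\sigma)\propto\exp\Big(\beta_c\sum_{x\sim y}\sigma_x\sigma_y+\sum_{x\in V}\xi_x\sigma_x\Big),\qquad\sigma\in\{\pm1\}^V .
\]
Here $\beta_c=\frac12\log(1+\sqrt2)$, the first sum is over edges with an endpoint in $V$, and $\sigma=\zeta$ on $\partial V$. For infinite $V$ there is a unique Gibbs measure (see Lemma \ref{l:mix}), denoted in the same way. Expectations and covariances are written $\av{\cdot}^\zeta_{V,\xi}$ and $\av{\cdot\,;\cdot}^\zeta_{V,\xi}$, and we omit $V$ and $\zeta$ when $V=\Zb^2$. The \emph{boundary influence} is
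\[
\Delta_n(x):=\tfrac12\big(\av{\sigma_x}^+_{\Lambda_n(x),\xi}-\av{\sigma_x}^-_{\Lambda_n(x),\xi}\big),\qquad\Delta_n:=\Delta_n(0).
\]
The symbols $\Pb$ and $\Eb$ refer to the field. Since $e^{\xi_x\sigma_x}$ is proportional to $1+t_x\sigma_x$, where
\[
t_x:=\tanh\xi_x,
\]
all our hypotheses will be stated in terms of the bounded variables $t_x$.

\paragraph*{Scaling}
Let $\Omega\subseteq\Rb^2$ be open, let $\Omega_a=\Omega\cap a\Zb^2$, and let $S_a(x)$ be the square of side $a$ centred at $x$. We place the model on $\Omega_a$, with a deterministic boundary condition $\zeta^a$ and a random field $\xi^a$. The magnetisation field and the rescaled disorder are
\[
\Phi^a:=a^{-1/8}\sum_{x\in\Omega_a}\sigma_x\ind_{S_a(x)},\qquad X^a:=a^{-15/8}\sum_{x\in\Omega_a}t_x\ind_{S_a(x)} .
\]
Fix $\alpha<-1/8$. As in \cite{BS}, we view $\Phi^a$ as an element of the Polish space $\Cc^\alpha_{loc}(\Omega)$ of \cite{FM}, whose topology is given by the Besov--H\"older seminorms $\|\chi\Phi\|_{\Cc^\alpha}$, $\chi\in C_c^\infty(\Omega)$. Let $\mu^{\xi,a}\in\Mc_1(\Cc^\alpha_{loc}(\Omega))$ be the quenched law of $\Phi^a$, and let $\mu^a$ be its law in zero field. We let $a\downarrow0$ along any sequence for which the following hold.
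\begin{itemize}
\item[(A1)] Every bounded part of $\partial\Omega$ has upper box dimension less than $7/4$, and $\mu^a$ converges weakly to some $\mu$.
\item[(A2)] The variables $(\xi^a_x)_{x\in\Omega_a}$ are independent. The functions
\[
h^a:=a^{-15/8}\sum_{x\in\Omega_a}\Eb[t_x]\ind_{S_a(x)},\qquad v^a:=a^{-7/4}\sum_{x\in\Omega_a}\Var(t_x)\ind_{S_a(x)}
\]
are bounded on bounded sets, uniformly in $a$, and converge as distributions on $\Rb^2$ to functions $h$ and $\lambda^2$.
\end{itemize}
By \cite{CGN15,FM}, (A1) holds for $\Omega=\Rb^2$ and in the setting of \cite{BS}. For other domains and boundary conditions, Lemma \ref{l:mix} transfers tightness from the plane, so $\mu^a$ always converges along subsequences.

\paragraph*{Statement}
Let $\rho_\eps$ be a standard non-negative mollifier supported in the ball of radius $\eps<1$. Let $\chi_\eps\in C_c^\infty(\Omega)$ take values in $[0,1]$, be supported at distance more than $2\eps$ from $\Omega^c$, and equal $1$ on any given compact subset of $\Omega$ once $\eps$ is small. Put $T_\eps\Phi=\chi_\eps\,(\rho_\eps*\Phi)$. Let $W$ be a white noise on $\Rb^2$ and $X:=\lambda W+h$.

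\begin{thm}\label{t:conv}
Assume (A1) and (A2). Then
\[
(X^a,\mu^{\xi,a})\Rightarrow(X,\mu^X_{\lambda,h})\qquad\text{in }H^{-2}_{loc}(\Rb^2)\times\Mc_1(\Cc^\alpha_{loc}(\Omega)),
\]
where $\mu^X_{\lambda,h}$ is a measurable function of $X$, and this function depends only on $\mu,\lambda,h$.

If $\Omega$ is bounded, then for every bounded continuous $F$ the limit
\begin{equation}\label{e:Z}
\Zc[F]:=\lim_{\eps\downarrow0}\Zc_\eps[F],\qquad
\Zc_\eps[F]:=\int F(\Phi)\,e^{X(T_\eps\Phi)-\frac12\|\lambda T_\eps\Phi\|_{L^2}^2}\,\mu(\d\Phi),
\end{equation}
exists in $L^2(\Pb)$. Almost surely $\Zc[1]>0$ and $\mu^X_{\lambda,h}[F]=\Zc[F]/\Zc[1]$. The partition function $\av{\prod_x(1+t_x\sigma_x)}^{\zeta^a}_{\Omega_a,0}$ converges to $\Zc[1]$ jointly with $(X^a,\mu^{\xi,a})$.
\end{thm}

The next two theorems concern $\Omega=\Rb^2$ and constants $\lambda\ge0$, $h\in\Rb$. The positive constants $c,C$, and those implied by $\asymp$, are universal.

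\begin{thm}\label{t:mass}
Let $m:=\lambda^{8/7}+|h|^{8/15}$.
\begin{itemize}
\item[(i)] For all non-negative $f,g\in C_c^\infty(\Rb^2)$,
\[
c\iint\frac{f(x)g(y)}{|x-y|^{1/4}}e^{-Cm|x-y|}\d x\d y
\le\Eb\Cov_{\mu^X_{\lambda,h}}\!\big(\Phi(f),\Phi(g)\big)
\le C\iint\frac{f(x)g(y)}{|x-y|^{1/4}}e^{-cm|x-y|}\d x\d y .
\]
\item[(ii)] For all $r>0$, we have $\Eb\sup_{F,G}|\Cov_{\mu^X_{\lambda,h}}(F,G)|\le Ce^{-cmr}$. The supremum is over measurable $F,G$ bounded by $1$ that depend on the field in $\{|x|<r\}$ and $\{|x|>5r\}$ respectively.
\item[(iii)] For $h>0$, we have $\Eb\,\mu^X_{\lambda,h}[\Phi(f)]=M(\lambda,h)\int f$ for all $f\in C_c^\infty(\Rb^2)$, where
\[
M(\lambda,h)\asymp\frac{h}{\lambda^2+h^{14/15}} .
\]
\end{itemize}
\end{thm}

\begin{thm}\label{t:iff}
For each $a$, let $(\xi^a_x)_{x\in a\Zb^2}$ be i.i.d.\ with an arbitrary law on $\Rb$. Then $\mu^{\xi,a}$ converges in law to a random measure that is not almost surely a point mass if and only if the limits
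\[
\lambda^2=\lim_{a\downarrow0}a^{-7/4}\Var(\tanh\xi^a_0),\qquad h=\lim_{a\downarrow0}a^{-15/8}\,\Eb[\tanh\xi^a_0]
\]
exist and are finite. The limit is then $\mu^X_{\lambda,h}$, and its law determines $(\lambda,h)$.
\end{thm}

For fields of the form used in \cite{BS}, this gives the optimal moment exponent.

\begin{cly}\label{c:mom}
Let $\xi^a_x=a^{7/8}\lambda(x)\omega_{x/a}+a^{15/8}h(x)$, where $\lambda,h$ are bounded and continuous on $\Omega$ and vanish elsewhere, and the $\omega_x$ are i.i.d.\ with mean zero and variance one. Assume (A1). If $\Eb|\omega_0|^{15/7}<\infty$, or if $\omega_0$ is symmetric, then (A2) holds. For each $p<15/7$ there is a law with $\Eb|\omega_0|^p<\infty$ for which, with $\Omega=\Rb^2$, $\lambda=1$ and $h=0$, every limit point of $\mu^{\xi,a}$ is almost surely a point mass.
\end{cly}

The main ingredient of Theorems \ref{t:mass} and \ref{t:iff} is the following lattice estimate.

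\begin{thm}\label{t:lat}
Let $(\xi_x)_{x\in\Zb^2}$ be i.i.d.\ with an arbitrary law on $\Rb$, and set
\begin{equation}\label{e:m}
b:=\Eb[t_0],\qquad s:=\Var(t_0)^{1/2},\qquad\m:=s^{8/7}+|b|^{8/15}.
\end{equation}
There are universal $c,C>0$ such that for all $N\ge1$ and $x\ne0$,
\[
\Eb\Delta_N\le CN^{-1/8}e^{-c\m N},\qquad\Eb\av{\sigma_0;\sigma_x}_\xi\le C|x|^{-1/4}e^{-c\m|x|}.
\]
If $\Eb[t_0^2]\le1/2$, then also
\[
\Eb\Delta_N\ge cN^{-1/8}e^{-C\m N},\qquad\Eb\av{\sigma_0;\sigma_x}_\xi\ge c|x|^{-1/4}e^{-C\m|x|}.
\]
\end{thm}

Some restriction is needed for the lower bounds, since $\m\le2$ while very large fields freeze the spins.

\begin{rem}
Under the hypotheses of \cite[Theorem 1.1]{BS}, the difference $X^a-\lambda W^{\omega,a}-h$ tends to zero, where $W^{\omega,a}$ is the discrete noise of that paper. The ratio of the two normalisations of the partition function tends to one by \cite[Lemma 3.5]{BS}. Hence the limit in Theorem \ref{t:conv} is the one constructed there. Formula \eqref{e:Z} gives a meaning to the formal Gibbs density discussed in \cite{BS}, although the limit is shown there to be singular with respect to $\mu$.
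\end{rem}

\begin{rem}
Theorem \ref{t:iff} shows that there is no L\'evy regime. For example, if $\omega$ is symmetric with $\Pb(|\omega|>u)\sim u^{-p}$ and $0<p<2$, then $\Eb\tanh^2(\eps\omega)\sim c_p\eps^p$. The field $a^{7/(4p)}\omega$ therefore leads to the model driven by Gaussian white noise. In contrast, pinning and polymer models with heavy-tailed weights have limits driven by stable noise; see \cite{Go}.
\end{rem}

\paragraph*{Discussion}
Two cases of Theorem \ref{t:lat} are known. For a centred Gaussian field of variance $\eps^2$, Ding, Huang and Xia \cite{DHX} proved that the boundary influence decays as $N^{-1/8}e^{-\Theta(\eps^{8/7}N)}$; this is the closest earlier work. For a constant field $H$, the mass of order $H^{8/15}$ is due to Camia, Jiang and Newman \cite{CJN}. The corresponding continuum field, which is the case $\lambda=0$ here, was constructed in \cite{CGN16}, and its magnetisation exponent $1/15$ was found in \cite{CGN14}. We are not aware of earlier sharp bounds for non-Gaussian fields such as $\pm\eps$, or for the crossover between mean and variance. The questions of \cite{BS} on interfaces are treated by Huang, Papon and Xia \cite{HPX}.

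The plan of our proof of Theorem \ref{t:lat} comes from Ding and Xia \cite{DX} and Aizenman, Harel and Peled \cite{AHP}. A bound of Aizenman--Wehr type says that the set influenced by the boundary is at most one-dimensional, while the tortuosity principle of Aizenman and Burchard \cite{AB} says that such a set contains no long path. We use the disagreement percolation of \cite{AHP} and its relation to the surface tension. From \cite{DHX} we take the idea of combining these at criticality with the inequality of \cite{DSS}, with crossing estimates for disagreements, and with chaos expansions below the correlation length.

What allows us to treat every law is that, at $\beta_c$, the surface tension of an annulus is bounded uniformly in the field. The Aizenman--Wehr step then reduces to the Cauchy--Schwarz inequality and needs no Gaussian shift. When the mean dominates, the same step can be carried out with thermal fluctuations in place of those of the disorder.

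Theorem \ref{t:conv} is proved by mollifying the spin field and computing second moments, as in the $L^2$ construction of Gaussian multiplicative chaos (see \cite{Sh} for the general theory). Unlike the argument of \cite{CSZ,BS}, this does not need the limits of the spin correlations in $\Omega$.

\paragraph*{Open problems}
Our bounds give the decay rate only up to constants. It would be interesting to show that the rate exists and to study its regularity in $h/\lambda^{15/7}$. We also work only at $\beta_c$. At lower temperatures the surface tension is not bounded, and our argument says nothing about non-Gaussian fields there.

\paragraph*{Organisation}
Section \ref{s:pre} collects the tools. Sections \ref{s:uni} and \ref{s:tight} prove Theorem \ref{t:conv}, and Section \ref{s:exp} proves Theorem \ref{t:lat}. In Section \ref{s:plane} we deduce Theorems \ref{t:mass} and \ref{t:iff} and Corollary \ref{c:mom}. Appendix \ref{s:mom} contains moment bounds for the pure model, and Appendix \ref{s:tort} contains the tortuosity estimate.

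\section{Preliminaries}\label{s:pre}

\paragraph*{The critical model}
Besides the FKG and GHS inequalities, we use the following facts. First, by \cite{CHI},
\begin{equation}\label{e:pure}
\av{\sigma_0}^+_{\Lambda_n,0}\asymp n^{-1/8},\qquad\av{\sigma_0\sigma_x}_0\sim C_*|x|_2^{-1/4}\quad(|x|\to\infty),
\end{equation}
for some $C_*>0$. Second, for the critical FK-Ising model on an annulus of fixed aspect ratio, with any boundary condition, the probability that no open path joins the two boundaries is bounded below \cite{DHN}.

Third, consider a ferromagnetic Ising model on a finite graph, a vertex $o$ and a set of vertices $B$. By \cite[Theorem 1.1]{DSS}, the difference $\av{\sigma_o\mid\sigma_B\equiv+}-\av{\sigma_o\mid\sigma_B\equiv-}$ is largest when the external field vanishes. In particular,
\begin{equation}\label{e:dss}
\Delta_n(x)\le Cn^{-1/8}\qquad\text{for every field.}
\end{equation}

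\paragraph*{Surface tension and mixing}
Consider the model at $\beta_c$ on a finite subgraph of $\Zb^2$, with any field. A boundary condition can be regarded as part of the field. For disjoint sets of vertices $A,B$, let $Z^{\eta\zeta}$ be the partition function restricted to $\sigma_A=\eta$, $\sigma_B=\zeta$, and put
\[
\tau(A,B):=\log\frac{Z^{++}Z^{--}}{Z^{+-}Z^{-+}} .
\]

\begin{lem}\label{l:mix}
For all $\eta,\zeta,\zeta'$,
\begin{equation}\label{e:ratio}
\Pt(\sigma_A=\eta\mid\sigma_B=\zeta)\le e^{2\tau(A,B)}\,\Pt(\sigma_A=\eta\mid\sigma_B=\zeta').
\end{equation}
There is a universal, finite, non-decreasing function $\bar\tau$ with $\bar\tau(0+)=0$ such that
\[
0\le\tau(A,B)\le\bar\tau(\varrho),\qquad\varrho:=(1+\diam A)/\dist(A,B).
\]
\end{lem}

\begin{proof}
By FKG, $G(\eta,\zeta)=\log\big(Z^{\eta\zeta}Z^{--}/(Z^{\eta-}Z^{-\zeta})\big)$ is increasing in each argument. So it takes values in $[0,\tau]$. The conditional law of $\eta$ given $\zeta$ is proportional to $Z^{\eta-}e^{G(\eta,\zeta)}$, which gives \eqref{e:ratio}.

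Now contract $A$ and $B$ to single vertices $u$ and $w$. The marginal of $(\sigma_u,\sigma_w)$ is a two-spin Ising model with coupling $\tau/4$. Changing the field at $u$ does not change $\tau$, so we may arrange that the effective field on $\sigma_u$ is zero. Then \cite{DSS} gives
\[
2\tanh(\tau/4)=\av{\sigma_u\mid\sigma_w=+}-\av{\sigma_u\mid\sigma_w=-}\le2\av{\sigma_u\sigma_w}_0 .
\]
The last correlation is at most the FK probability of an open path from $A$ to $B$ when $A\cup B$ is wired. Such a path crosses one of $C(\varrho)$ annuli of size comparable to $\dist(A,B)$ that avoid $A\cup B$. By \cite{DHN} and FKG, or by finite energy if $\dist(A,B)$ is bounded, its probability is at most $1-c(\varrho)$. Using concentric annuli around $A$ shows that it tends to $0$ with $\varrho$.
\end{proof}

We shall mostly use the lemma as follows. If the graphs and fields of two Gibbs measures agree within distance $r$ of $A$, then their marginals on $A$ agree up to a factor $\exp(2\bar\tau((1+\diam A)/r))$. In particular, infinite volume Gibbs measures are unique.

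\paragraph*{Disagreement percolation}
We recall the representation of \cite{AHP}; see also \cite[Section 2]{DHX}. Boundary conditions take values $\pm1$ in this paragraph. Add a spin $\sigma_e\in\{-1,0,1\}$ on each edge $e=xy$ with an endpoint in $V$, and replace the weight of that edge by $w(\sigma_x,\sigma_e)w(\sigma_y,\sigma_e)$, where
\[
w(i,j)=\ind_{\{i=j\}}+(e^{2\beta_c}-1)^{-1/2}\ind_{\{j=0\}} .
\]
This does not change the law of the vertex spins, and the weights satisfy the FKG lattice condition.

Let $\Qt^{\zeta/\zeta'}_{V,\xi}$ be the law of two independent such configurations $\sigma,\sigma'$, with boundary conditions $\zeta,\zeta'$ and the same field. Let $\Qt_\xi$ be its analogue on $\Zb^2$. Let $\Dc$ be the set of vertices and edges at which $\sigma>\sigma'$, and write $\lra$ for connection by a path whose vertices and edges lie in $\Dc$. The set $\Dc$ is increasing in $(\sigma,-\sigma')$. This gives the following property, which we use without further mention.

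\begin{quote}
Events increasing in $\Dc$ are positively correlated. If such an event depends only on $U\cup\partial U$ and the edges touching $U$, where $U\subseteq V$, then its conditional probability given the vertices outside $U$ and the edges not touching $U$ lies between its probabilities under $\Qt^{-/+}_{U,\xi}$ and $\Qt^{+/-}_{U,\xi}$.
\end{quote}

For an annulus $\Ab$ with inner and outer boundaries $A$ and $B$, we have
\begin{equation}\label{e:swap}
\begin{gathered}
\tfrac12\big(\av{\sigma_x}^+_{V,\xi}-\av{\sigma_x}^-_{V,\xi}\big)=\Qt^{+/-}_{V,\xi}(x\lra\partial V),\qquad
\av{\sigma_x;\sigma_y}^\zeta_{V,\xi}=4\,\Qt^{\zeta/\zeta}_{V,\xi}(x\lra y),\\
\Qt^{+/-}_{\Ab,\xi}(A\lra B)=1-e^{-\tau(A,B)} .
\end{gathered}
\end{equation}
Indeed, $\sigma-\sigma'$ has constant sign on each component of $\{\sigma\ne\sigma'\}$, and exchanging $\sigma$ and $\sigma'$ on a component preserves the weight. This gives the first two identities, the second through $2\av{\sigma_x;\sigma_y}=\Qt[(\sigma_x-\sigma'_x)(\sigma_y-\sigma'_y)]$. For the third, exchange on all components meeting $A$. This maps the pairs counted by $Z^{++}Z^{--}$ in which $A\not\lra B$ bijectively onto the pairs counted by $Z^{-+}Z^{+-}$.

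By \eqref{e:dss} the diameter of the cluster of $x$ is tight, so the second identity extends to $\Zb^2$. Consequently
\begin{equation}\label{e:two}
0\le\av{\sigma_x;\sigma_y}_\xi\le4\Delta_r(x)\Delta_r(y)\qquad\text{if }|x-y|\ge2r+2 .
\end{equation}

\paragraph*{Moment bounds}
Let $V\subseteq\Zb^2$, $n\ge1$, $U=V\cap\Lambda_n$ and $d(x)=n\wedge\dist(x,\Zb^2\setminus V)$. Suppose that for some $q\in(\frac14,\frac12]$ and $A_0<\infty$,
\begin{equation}\label{e:reg}
n^{-2}\sum_{x\in U}(d(x)/n)^{-q}\le A_0 .
\end{equation}
This holds with $q=\frac12$ for boxes, annuli and the plane. Under (A1) it also holds for $V=a^{-1}\Omega_a$ and $n=\lceil R/a\rceil$, with $q,A_0$ depending on $R$ but not on $a$. The reason is that, for some $D<7/4$, the proportion of sites within distance $r\ge a$ of $\partial\Omega$ is $O(r^{2-D})$.

For $x_1,\dots,x_k\in U$ put $d_i=d(x_i)\wedge\min_{j\ne i}(|x_i-x_j|\vee1)$. The following lemma is proved in Appendix \ref{s:mom}.

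\begin{lem}\label{l:mom}
Let $\sigma,\sigma'$ be independent zero-field configurations on $V$, each with any boundary condition, and let $\av\cdot$ denote expectation. The following hold with constants depending only on $q$ and $A_0$.
\begin{itemize}
\item[(i)] We have $|\av{\sigma_{x_1}\cdots\sigma_{x_k}}|\le C^k\prod_id_i^{-1/8}$ and $n^{-2k}\sum_{U^k}\prod_i(d_i/n)^{-q}\le(Ck)^k$.
\item[(ii)] Suppose that $|g_x|\le Bn^{-15/8}$ for $x\in U$, and that the row and column sums of $(|J_{xy}|)_{x,y\in U}$ are at most $Bn^{-7/4}$. Then $\av{e^{\sum g_x\sigma_x}}$ and $\av{e^{\sum J_{xy}\sigma_x\sigma'_y}}$ are at most $C_B<\infty$, and $C_B\to1$ as $B\to0$.
\item[(iii)] Let the $t_x$ be i.i.d.\ with mean $b$ and variance $s^2$. Put $u=s^2n^{7/4}$, $w=b^2n^{15/4}$ and $z=\av{\prod_{x\in U}(1+t_x\sigma_x)}$. Then
\[
|\Eb z-1|^2\le\psi(w),\qquad\Var z\le\psi(u+w)-\psi(w),
\]
where $\psi$ is an entire function with $\psi(0)=0$. If $V=\Lambda_n$, the same holds for $z=n^{1/8}\av{\sigma_0\prod_{x\ne0}(1+t_x\sigma_x)}$, with $1$ replaced by $n^{1/8}\av{\sigma_0}$ in the first bound.
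\end{itemize}
\end{lem}

\section{Identification of the limit}\label{s:uni}

In this section we show that $(X^a,\mu^{\xi,a})$ has at most one limit point, and that it has the form stated in Theorem \ref{t:conv}. Constants in Sections \ref{s:uni} and \ref{s:tight} may depend on $\Omega$, on the bounds in (A2) and on the support of the field.

\subsection{Convergence of weighted partition functions}

Let $\Et^a$ be the zero-field expectation on $\Omega_a$. Let $\Psi^a$ be obtained by averaging $T_\eps\Phi^a$ over each square $S_a(x)$. Then $a^{1/8}\Psi^a(x)=\sum_yT_{xy}\sigma_y$, where the matrix $T$ is non-negative with row and column sums at most one. For $\Theta\in\{\Phi^a,\Psi^a\}$ put $H(\Theta)=\prod_x(1+a^{1/8}t_x\Theta(x))$, and let
\[
Z^a[F]=\Et^a[F(\Phi^a)H(\Phi^a)],\qquad Z^a_\eps[F]=\Et^a[F(\Phi^a)H(\Psi^a)].
\]

\begin{prp}\label{p:Z}
Assume (A1) and (A2), and that the fields $\xi^a$ vanish outside a fixed bounded set. Then the limit \eqref{e:Z} exists in $L^2$, $\Zc[1]>0$ almost surely, and for bounded continuous $F_1,\dots,F_k$,
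\[
(X^a,Z^a[F_1],\dots,Z^a[F_k])\Rightarrow(X,\Zc[F_1],\dots,\Zc[F_k]).
\]
\end{prp}

We need two lemmas, which have the same hypotheses and are proved in the next subsection.

\begin{lem}\label{l:moll}
The variables $Z^a[1]$ and $Z^a_\eps[1]$ are bounded in $L^2$, uniformly in $\eps$ and small $a$, and
\[
\lim_{\eps\downarrow0}\limsup_{a\downarrow0}\sup_{|F|\le1}\Eb\big[(Z^a[F]-Z^a_\eps[F])^2\big]=0 .
\]
\end{lem}

\begin{lem}\label{l:fixed}
For fixed $\eps$, we have $(X^a,(Z^a_\eps[F_i])_{i\le k})\Rightarrow(X,(\Zc_\eps[F_i])_{i\le k})$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{p:Z}]
The limits in Lemma \ref{l:fixed} are functions of $X$, so the convergence holds jointly for two values of $\eps$. By Fatou's lemma and Lemma \ref{l:moll}, $\Zc_\eps[F]$ is Cauchy in $L^2$. The two lemmas then give the joint convergence.

For positivity, Jensen's inequality and Lemma \ref{l:mom}(ii) give
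\[
\Eb Z^a[1]=(1+o(1))\,\Et^a\big[e^{\int h^a\Phi^a}\big]\ge(1+o(1))\big/\Et^a\big[e^{-\int h^a\Phi^a}\big]\ge c .
\]
By uniform integrability, $\Eb\Zc[1]>0$. Now write $\Zc_\eps(W)$ and $\Zc(W)$ for $\Zc_\eps[1]$ and $\Zc[1]$ as functions of the white noise. For $g\in L^2(\Rb^2)$, the Cauchy--Schwarz inequality in \eqref{e:Z} gives
\[
\Zc_\eps(W+g)^2\le\Zc_\eps(W)\,\Zc_\eps(W+2g).
\]
The laws of $W$, $W+g$ and $W+2g$ are equivalent, so the same inequality holds almost surely for $\Zc$. Thus $\{\Zc=0\}$ is invariant under all Cameron--Martin shifts, up to null sets. Such an event has probability $0$ or $1$ \cite[Section 2.5]{Bo}, and the value $1$ has been excluded.
\end{proof}

Since $\mu^{\xi,a}[F]=Z^a[F]/Z^a[1]$, this identifies the limit when $\Omega$ is bounded.

In general, take $\varphi_R\in C_c^\infty(\Rb^2)$ with values in $[0,1]$ and equal to $1$ on $[-R,R]^2$. The \emph{truncated field} $\varphi_R(x)t_x$ satisfies the hypotheses of the proposition, and its rescaled disorder differs from $\varphi_RX^a$ by a term that tends to zero. Denote its partition functions by $Z^{a,R}$ and $\Zc^R$. Let $F$ be a bounded continuous function of finitely many $\Phi(f_i)$. By Lemma \ref{l:mix},
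\[
\big|\mu^{\xi,a}[F]-Z^{a,R}[F]/Z^{a,R}[1]\big|\le\delta_F(R),
\]
where $\delta_F(R)\to0$ is deterministic and independent of $a$. Hence every limit point $(X,\nu)$ of $(X^a,\mu^{\xi,a})$ satisfies $\nu[F]=\lim_{R\to\infty}\Zc^R[F]/\Zc^R[1]$ almost surely. Countably many such $F$ determine $\nu$. So $\nu$ is a function of $X$, and this function depends only on $\mu,\lambda,h$.

\subsection{Proof of Lemmas \ref{l:moll} and \ref{l:fixed}}

\begin{proof}[Proof of Lemma \ref{l:moll}]
We drop the superscript from $\Phi^a$ and $\Psi^a$, and use primes for an independent copy. Let $Q$ be a square containing the supports of all $h^a$ and $v^a$. For $\Theta\in\{\Phi,\Psi\}$ and $\Theta'\in\{\Phi',\Psi'\}$, independence of the $t_x$ gives
\[
\Eb[H(\Theta)H(\Theta')]=e^{Y(\Theta,\Theta')+O(a^{3/2})},\qquad
Y(\Theta,\Theta'):=\int h^a(\Theta+\Theta')+\int v^a\Theta\Theta' .
\]
The error is uniform, because there are $O(a^{-2})$ factors, each equal to $1+O(a^{7/4})$. By Lemma \ref{l:mom}(ii) and H\"older's inequality, $e^{Y(\Theta,\Theta')}$ is bounded in $L^2(\Et^a\otimes\Et^a)$. This proves the first assertion. Expanding the square and using $|e^x-e^y|\le|x-y|(e^x+e^y)$, we also get
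\[
\Eb\big[(Z^a[F]-Z^a_\eps[F])^2\big]\le C\max_{\Theta'}\|Y(\Phi,\Theta')-Y(\Psi,\Theta')\|_{L^2(\Et^a\otimes\Et^a)}+O(a^{3/2}).
\]

For a random function $\Theta$, write $\Gamma_\Theta(y,z)=\Et^a[\Theta(y)\Theta(z)]$. By Lemma \ref{l:mom}(i) with $k=2$, $\Gamma_\Phi$ is bounded in $L^{8q}$ on a neighbourhood of $Q^2$. Averaging operators are contractions, so $\Gamma_\Psi$ and $\Gamma_{\Phi-\Psi}$ are bounded in $L^{8q}(Q^2)$, uniformly in $\eps$ and $a$. The square of the norm in the last display is at most
\[
2\iint\big(h^a(y)h^a(z)+v^a(y)v^a(z)\Gamma_{\Theta'}(y,z)\big)\Gamma_{\Phi-\Psi}(y,z)\,\d y\d z\le C\|\Gamma_{\Phi-\Psi}\|_{L^2(Q^2)} .
\]
It remains to show that this tends to zero. We have $8q>2$, $\partial\Omega$ is a null set, and $\Phi-\Psi$ vanishes at distance more than $a$ from $\Omega$. By H\"older's inequality we may therefore replace $Q$ by an arbitrary compact set $K\subset\Omega$.

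For small $\eps$ and $a$, the restriction of $\Phi-\Psi$ to $K$ depends only on the spins in a fixed compact subset of $\Omega$, and does not involve $\chi_\eps$. Let $\widetilde\Gamma$ denote the same kernels for the zero-field model on $a\Zb^2$. By Lemma \ref{l:mix},
\[
0\le\Gamma_{\Phi-\Psi}\le C_K\widetilde\Gamma_{\Phi-\Psi}\qquad\text{as quadratic forms on }L^2(K).
\]
The Hilbert--Schmidt norm is monotone on positive operators, so it suffices to bound $\|\widetilde\Gamma_{\Phi-\Psi}\|_{L^2(K^2)}$. By \eqref{e:pure}, $\widetilde\Gamma_\Phi$ converges in $L^2_{loc}$ to $\Gamma(y,z)=C_*|y-z|_2^{-1/4}$. Hence $\widetilde\Gamma_{\Phi-\Psi}\to(1-\rho_\eps*)^{\otimes2}\Gamma$ in $L^2(K^2)$ as $a\downarrow0$, and this tends to zero as $\eps\downarrow0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:fixed}]
For $f\in C_c^\infty$, $X^a(f)$ is a sum of independent terms bounded by $Ca^{1/8}$. Its mean tends to $\int hf$ and its variance to $\int\lambda^2f^2$, so $X^a(f)\Rightarrow X(f)$ by the central limit theorem. For $\chi\in C_c^\infty$, the Fourier transform of $\chi X^a$ has a uniformly bounded second moment. Thus $\Eb\|\chi X^a\|^2_{H^{-3/2}}\le C_\chi$, and $X^a\Rightarrow X$ in $H^{-2}_{loc}$.

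Next, $\sum_xa^{1/4}t_x^2\delta_x$ converges weakly in probability to $\lambda^2\d x$. Indeed its mean converges, and its variance against a bounded function is at most $Ca^{1/2}\sum_x\Eb t_x^2=O(a^{1/4})$, because $t_x^4\le t_x^2$. The convergence is automatically uniform over test functions with bounded $C^1$ norm.

Suppose first that $F\ge0$ vanishes when $\|T_\eps\Phi\|_{C^2}>A$. Expanding the logarithm to second order gives
\[
\log H(\Psi^a)=X^a(T_\eps\Phi^a)-\tfrac12\|\lambda T_\eps\Phi^a\|_{L^2}^2+o(1),
\]
where the supremum of the error over $\{F(\Phi^a)\neq0\}$ tends to zero in $\Pb$-probability. For such $F$, the integral in \eqref{e:Z} is a jointly continuous function of $(X,\mu)$. The claim follows from the continuous mapping theorem.

For general $F$, multiply by a continuous cutoff $\vartheta_A$, increasing in $A$, that equals $1$ when $\|T_\eps\Phi\|_{C^2}\le A/2$ and vanishes when $\|T_\eps\Phi\|_{C^2}>A$. By Lemma \ref{l:mom}(ii),
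\[
\Eb Z^a_\eps[1-\vartheta_A]\le\Et^a\big[(1-\vartheta_A)e^{\int h^a\Psi^a}\big]\le C\mu^a(\|T_\eps\Phi\|_{C^2}>A/2)^{1/2},
\]
which tends to zero uniformly in $a$ as $A\to\infty$. By Fatou's lemma $\sup_A\Eb\Zc_\eps[\vartheta_A]<\infty$, so $\Zc_\eps[F\vartheta_A]\to\Zc_\eps[F]$ in $L^1$. This removes the cutoff.
\end{proof}

\section{Tightness}\label{s:tight}

We argue as in \cite[Section 4]{BS}, after localising the field. It suffices to show that the averaged laws $\Eb\mu^{\xi,a}$ are tight. For this it is enough that $\chi\Phi^a$ be tight in $\Cc^\alpha$ under these laws, for every $\chi\in C_c^\infty(\Omega)$.

By Lemma \ref{l:mix} we can choose $R$ so that truncating the field changes the quenched law of $\chi\Phi^a$ by a factor of at most $2$. For compact $\Kc\subset\Cc^\alpha$ and $\eta>0$,
\begin{align*}
\Eb\mu^{\xi,a}(\chi\Phi\notin\Kc)&\le\Pb(Z^{a,R}[1]<\eta)+2\eta^{-1}\Eb Z^{a,R}[\ind_{\{\chi\Phi\notin\Kc\}}]\\
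&\le\Pb(Z^{a,R}[1]<\eta)+C\eta^{-1}\mu^a(\chi\Phi\notin\Kc)^{1/2},
\end{align*}
by Cauchy--Schwarz and Lemma \ref{l:mom}(ii). Since $\Zc^R[1]>0$, the first term is uniformly small when $\eta$ is small. The second is then small for a suitable $\Kc$, because $(\mu^a)$ is tight. Together with Section \ref{s:uni}, this proves Theorem \ref{t:conv}. \qed

\section{Exponential decay}\label{s:exp}

In this section the field is i.i.d.\ on $\Zb^2$, and $b,s,\m$ are as in \eqref{e:m}. Constants never depend on the law of the field. Put $\Ab_L=\Lambda_{4L}\setminus\Lambda_L$ and
\[
\tau_L:=\tau(\Lambda_L,\partial\Lambda_{4L}),\qquad\pi_L:=\Qt^{+/-}_{\Ab_L,\xi}(\Lambda_L\lra\partial\Lambda_{4L})=1-e^{-\tau_L}.
\]
These depend only on the field in $\Ab_L$. By \emph{tiles of radius $n$} we mean the boxes $\Lambda_n(z)$ with $z\in(2n+1)\Zb^2$. A \emph{chain} is a sequence of distinct tiles in which consecutive tiles share a side.

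\subsection{Proof of Theorem \ref{t:lat}}

We use three lemmas. The first bounds the size of the set influenced by the boundary.

\begin{lem}\label{l:AW}
If $s>0$, then $\Eb\Delta_N\le C/(sN)$ for all $N\ge1$. If $s=0$ and $b\ne0$, then $\Delta_N\le C|b|^{-7/15}/N$.
\end{lem}

The second says that the model looks critical below the scale $1/\m$. For $n\ge1$, let $\Oc_n(x)$ be the event that $\Dc$ contains a circuit in $\Lambda_{2n}(x)\setminus\Lambda_n(x)$ surrounding $x$. Call $x$ \emph{$n$-good} if
\[
\Qt^{-/+}_{\Lambda_{4n}(x),\xi}(\Oc_n(x))\ge c_0\qquad\text{and}\qquad\Delta_{2n}(x)\ge c_0n^{-1/8}.
\]
This depends only on the field in $\Lambda_{4n}(x)$. By convention every vertex is $0$-good.

\begin{lem}\label{l:good}
For a suitable universal $c_0>0$, we have $\Pb(x\text{ is $n$-good})\to1$ as $\m n\to0$, uniformly in $n$ and in the law of the field.
\end{lem}

The third, proved in Appendix \ref{s:tort}, excludes short crossings. Let
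\[
\Sc:=\{x:2L\le|x|\le3L,\ x\lra\partial\Ab_L\}.
\]

\begin{lem}\label{l:tort}
For all $M\ge1$ and $\eps>0$ there is $\delta>0$ such that the following event has $\Qt^{+/-}_{\Ab_L,\xi}$-probability at most $\eps$, for every $L\ge1/\delta$ and every field. There is a curve in $\Rb^2$ of length at most $ML$, with endpoints at least $L/2$ apart, all of whose points lie within distance $\delta L$ of $\Sc$. (Lengths and distances are Euclidean here.)
\end{lem}

We record two consequences of Lemma \ref{l:good}. By \cite{LSS}, a family of Bernoulli variables with a dependency graph of bounded degree dominates an i.i.d.\ family, whose parameter tends to $1$ with the marginals. So we can fix a universal $\eps_0\in(0,1)$ with the following property.
\begin{itemize}
\item[(G)] Let $\m n\le\eps_0$. On any set of vertices in which each is within distance $8n$ of at most $100$ others, the indicators of being $n$-good dominate i.i.d.\ Bernoulli variables of parameter $1-2^{-8}$.
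\end{itemize}
Next, let $\Ec_n(x)$ be the event that a circuit as in $\Oc_n(x)$ is connected to $x$ inside $\Lambda_{2n}(x)$. Given the outermost such circuit, the law inside it is $\Qt^{+/-}$. By \eqref{e:swap} and monotonicity in the domain, $x$ is then connected to the circuit with probability at least $\Delta_{2n}(x)$. Hence, if $x$ is $n$-good, then in any volume containing $\Lambda_{4n}(x)$ and for any boundary conditions,
\begin{equation}\label{e:E}
\Qt(\Oc_n(x))\ge c_0,\qquad\Qt(\Ec_n(x))\ge c_0^2n^{-1/8}.
\end{equation}
On $\Ec_n(x)$, any path in $\Dc$ from $\Lambda_n(x)$ to $\partial\Lambda_N(x)$ is connected to $x$. By FKG, for $n$-good $x$ and $N\ge4n$,
\begin{equation}\label{e:qm}
\Qt^{+/-}_{\Lambda_N(x),\xi}\big(\Lambda_n(x)\lra\partial\Lambda_N(x)\big)\le C(2n+1)^{1/8}\Delta_N(x).
\end{equation}
This also holds for $n=0$.

\begin{proof}[Proof of the upper bounds]
If $\m=0$, they follow from \eqref{e:dss} and \eqref{e:two}. Assume $\m>0$.

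\emph{Step 1. For all $A,\eps>0$ there is $K=K(A,\eps)$ such that, if $\Eb\Delta_N\le A\m^{-7/8}/N$ for all $N$, then $\Eb\pi_L\le\eps$ for all $L\ge K/\m$.}

Use tiles of radius $n=\lfloor\eps_0/\m\rfloor$. Since $\m\le2$, their side $\ell=2n+1$ satisfies $\ell\asymp1/\m$. Call a tile good if its centre is $n$-good, and let $Y$ be the number of good tiles that meet $\Sc$. By \eqref{e:qm}, when $L/\ell$ is large,
\begin{equation}\label{e:Y}
\Eb\,\Qt^{+/-}_{\Ab_L,\xi}[Y]\le C(L/\ell)^2\ell^{1/8}\,\Eb\Delta_{\lfloor L/2\rfloor}\le CA\,L/\ell .
\end{equation}

A crossing of $\Ab_L$ contains a path in $\Sc$ from $\{|x|=2L\}$ to $\{|x|=3L\}$. Erasing loops from the sequence of tiles it visits gives a chain of $k\ge L/\ell$ tiles, all meeting $\Sc$, whose first and last centres are at least $L/2$ apart. Given $M\ge1$, one of the following must occur.
\begin{itemize}
\item[(a)] At least half of these tiles are not good. By (G), such a chain exists with probability at most $C(L/\ell)^2\sum_{k\ge L/\ell}4^k\,2^k\,2^{-4k}$.
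\item[(b)] $Y\ge ML/(2\ell)$. By \eqref{e:Y}, this has probability at most $CA/M$.
\item[(c)] $k\le ML/\ell$. Then the polygonal line through the centres has length at most $ML$ and stays within distance $2\ell$ of $\Sc$.
\end{itemize}
Choose $M$ so that (b) has probability at most $\eps/3$. Take $\delta$ from Lemma \ref{l:tort} for $M$ and $\eps/3$. If $L/\ell$ is large enough in terms of $\delta$ and $\eps$, then (a) and (c) also have probability at most $\eps/3$.

\medskip
\emph{Step 2. For every law there is $L\le C/\m$ with $\Eb\pi_L\le\eps_1:=8^{-16}$.}

Suppose $b\ne0$, and let $\bar\pi_L$ and $\bar\tau_L$ refer to the constant field $H$ with $\tanh H=b$. By the second part of Lemma \ref{l:AW} and Step 1, there is a universal $K_1$ such that $\bar\pi_L\le\eps_1/2$ for $L=\lceil K_1|b|^{-8/15}\rceil$.

We first treat the case $s^{8/7}\le\kappa|b|^{8/15}$, for a small $\kappa$ to be chosen. For the four constant boundary conditions $\zeta\in\{++,+-,-+,--\}$ on $\Ab_L$, put $z^\zeta=\av{\prod_x(1+t_x\sigma_x)}^\zeta_{\Ab_L,0}$. Then $\Eb z^\zeta$ is the same quantity for the constant field, so
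\[
|\pi_L-\bar\pi_L|\le|\tau_L-\bar\tau_L|\le\sum_\zeta\big|\log(z^\zeta/\Eb z^\zeta)\big| .
\]
Apply Lemma \ref{l:mom}(iii) with $n=4L$. Here $w\le C$ and $u\le C\kappa^{7/4}$, so $\Var z^\zeta\to0$ uniformly as $\kappa\to0$.

We also have $\Eb z^\zeta\ge c$. For $|b|\le\frac12$ this follows from Lemma \ref{l:mom}(ii) and
\[
\Eb z^\zeta=(1-b^2)^{|\Ab_L|/2}\av{e^{H\sum\sigma_x}}\ge(1-b^2)^{|\Ab_L|/2}\big/\av{e^{-H\sum\sigma_x}} .
\]
For $|b|>\frac12$ the annulus has bounded size, and it is enough to keep the configuration $\sigma\equiv\operatorname{sign}b$. By Chebyshev's inequality we can therefore fix a universal $\kappa>0$ for which $\Eb\pi_L\le\eps_1$. In this case $L\le C/\m$.

If instead $s^{8/7}>\kappa|b|^{8/15}$, then $1/s\le C\m^{-7/8}$. The first part of Lemma \ref{l:AW} and Step 1 then apply directly.

\medskip
\emph{Step 3. Coarse graining.}
Let $L$ be as in Step 2, let $N\ge20L$, and put $k=\lceil N/(3L)\rceil$. Within $\{2N\le|x|\le3N\}$, a crossing of $\Ab_N$ visits a chain of $k$ tiles of radius $L$. There are at most $Ck^24^k$ such chains. In each, at least $k/16$ centres $z$ are congruent modulo $4(2L+1)$. The corresponding annuli $z+\Ab_L$ lie in $\Ab_N$, are disjoint and non-adjacent, and are all crossed.

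For a given chain, the quenched probability of this is at most the product of the corresponding translates of $\pi_L$, and these are independent under $\Pb$. Hence $\Eb\pi_N\le Ck^24^k8^{-k}$. By Lemma \ref{l:mix}, $\tau_N\le C$, and so $\tau_N\le C\pi_N$. We conclude that
\begin{equation}\label{e:tau}
\Eb\pi_N\le\Eb\tau_N\le Ce^{-c\m N}\qquad\text{for all }N\ge1 .
\end{equation}
Finally $\Delta_{4N}\le\Delta_{N-1}\pi_N\le CN^{-1/8}\pi_N$, and $\Delta_N$ is decreasing in $N$. This gives the bound on $\Eb\Delta_N$. The bound on the covariance follows from \eqref{e:two}, in which the two factors are independent.
\end{proof}

\begin{proof}[Proof of the lower bounds]
By \eqref{e:two} with $|x|=2N+2$, it suffices to bound $\Eb\av{\sigma_0;\sigma_x}_\xi=4\,\Eb\Qt_\xi(0\lra x)$ from below.

Suppose that $\m\le\eps_0$, and let $n=|x|\wedge\lfloor\eps_0/\m\rfloor\ge1$. Join $0$ to $x$ by points $z_0,\dots,z_k$ with $|z_{i+1}-z_i|=2n$, as follows. Move horizontally and then vertically until the remaining displacement $(d_1,d_2)$ has norm at most $2n$. Finish with the steps $(d_1,2n)$, $(0,-2n)$, $(2n,d_2)$, $(-2n,0)$. Then $k\le C(1+\m|x|)$, and by (G) all the $z_i$ are $n$-good with probability at least $2^{-k-1}$.

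Circuits realising $\Oc_n(z_i)$ and $\Oc_n(z_{i+1})$ must meet, since their interiors intersect and are not nested. When all the $z_i$ are good, FKG and \eqref{e:E} give
\[
\Qt_\xi(0\lra x)\ge\Qt_\xi\Big(\Ec_n(0)\cap\Ec_n(x)\cap\bigcap_{0<i<k}\Oc_n(z_i)\Big)\ge c_0^{k+3}n^{-1/4}.
\]
Since $n\le|x|$, this proves the claim.

Suppose now that $\m>\eps_0$. As $\Eb t_0^2\le\frac12$, we have $\Pb(|t_0|\le0.9)\ge\frac13$. So with probability at least $c^{|x|}$, we have $|t_y|\le0.9$ along a fixed shortest path from $0$ to $x$. By finite energy this path then lies in $\Dc$ with probability at least $c^{|x|}$. This suffices, because $c^{2|x|}\ge e^{-C\m|x|}$.
\end{proof}

\subsection{Proof of Lemma \ref{l:AW}}

Since $\Delta_N\le1$ is decreasing in $N$, it suffices to bound $\Eb\Delta_{3N}$. By monotonicity in the domain,
\begin{equation}\label{e:3N}
2\Delta_{3N}(x)\le\av{\sigma_x}^+_{\Lambda_{2N},\xi}-\av{\sigma_x}^-_{\Lambda_{2N},\xi},\qquad x\in\Lambda_N .
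\end{equation}

Suppose that $s>0$. Let $\xi'$ be the field $\xi$ set to zero on $\Lambda_N$, and let
\[
D:=\log\Big\langle\prod_{x\in\Lambda_N}(1+t_x\sigma_x)\Big\rangle^+_{\Lambda_{2N},\xi'}-\log\Big\langle\prod_{x\in\Lambda_N}(1+t_x\sigma_x)\Big\rangle^-_{\Lambda_{2N},\xi'} .
\]
Lemma \ref{l:mix} gives $|D|\le C$. For $x\in\Lambda_N$, let $k_x^\pm$ be the value of $\av{\sigma_x}^\pm_{\Lambda_{2N},\xi}$ when $\xi_x$ is set to zero. These do not depend on $t_x$, and they satisfy $k_x^+\ge k_x^-$ and $|k^\pm_x|\le\tanh4\beta_c<1$. A direct computation gives
\[
\frac{\partial D}{\partial t_x}=\frac{k^+_x-k^-_x}{(1+t_xk_x^+)(1+t_xk_x^-)},\qquad
\av{\sigma_x}^+_{\Lambda_{2N},\xi}-\av{\sigma_x}^-_{\Lambda_{2N},\xi}=(1-t_x^2)\frac{\partial D}{\partial t_x}.
\]
By the first identity, $D-\frac14(k^+_x-k^-_x)t_x$ is increasing in $t_x$. By the second and \eqref{e:3N}, $k_x^+-k_x^-\ge c\Delta_{3N}(x)$. Therefore
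\[
\Cov(D,t_x)\ge\tfrac14s^2\,\Eb[k^+_x-k^-_x]\ge cs^2\,\Eb\Delta_{3N}.
\]
Summing over $x$ and applying Cauchy--Schwarz,
\[
cs^2N^2\,\Eb\Delta_{3N}\le\Cov\Big(D,\sum_{x\in\Lambda_N}t_x\Big)\le CsN .
\]

Now let the field be a constant $H$. By symmetry we may assume $H>0$, so that $H\ge b$. We have $\av{\sigma_0}_H\le CH^{1/15}$ by \cite{CGN14}. By GHS, $\av{\sigma_0}^+_{\Lambda_R,H}$ is concave in $H\ge0$, and it is non-negative, so its derivative is at most its value divided by $H$. Letting $R\to\infty$ and using Fatou's lemma,
\[
\sum_y\av{\sigma_0;\sigma_y}_H\le CH^{-14/15}\le Cb^{-14/15}.
\]
Put $\Sigma=\sum_{x\in\Lambda_N}(\sigma_x-\av{\sigma_x}_H)$. By \eqref{e:3N} and Lemma \ref{l:mix},
\[
N^2\Delta_{3N}\le\av\Sigma^+_{\Lambda_{2N},H}-\av\Sigma^-_{\Lambda_{2N},H}\le C\av{|\Sigma|}_H\le C\av{\Sigma^2}_H^{1/2}\le CNb^{-7/15}.
\]
This completes the proof. \qed

\subsection{Proof of Lemma \ref{l:good}}

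We take $x=0$ and start in zero field. Under $\Qt_0$, the edges that lie in $\Dc$ together with their endpoints form a bond percolation that is positively associated and invariant under the symmetries of $\Zb^2$. For any such percolation, \cite[Theorem 1]{KT} bounds the probability of crossing an $8n\times2n$ rectangle in the long direction from below by a universal homeomorphism of $[0,1]$, applied to the probability of crossing it in the short direction.

Let $y=(12n,0)$. If $0\lra y$, then $0\lra\partial\Lambda_n$, $y\lra\partial\Lambda_n(y)$, and one of the four $8n\times2n$ rectangles covering $\{2n\le|z|\le4n\}$ is crossed in the short direction. If $p_n$ is the probability of such a crossing, then \eqref{e:pure}, \eqref{e:dss} and \eqref{e:swap} give
\[
cn^{-1/4}\le\Qt_0(0\lra y)\le Cn^{-1/4}p_n .
\]
So short crossings, and hence long crossings, have probability bounded below. Gluing long crossings by FKG, or using finite energy for bounded $n$, gives $\Qt_0(\Oc_n(0))\ge c$. By Lemma \ref{l:mix} the same holds, with another constant, under $\Qt:=\Qt^{-/+}_{\Lambda_{4n},0}$.

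We now switch on the field. All limits below are as $\m n\to0$, which forces $\m\to0$. Let $H=\prod_{x\in\Lambda_{4n}}(1+t_x\sigma_x)(1+t_x\sigma'_x)$, so that $\Qt^{-/+}_{\Lambda_{4n},\xi}(E)=\Qt[\ind_EH]/\Qt[H]$. Let $\widetilde H$ be the same weight for an independent pair of configurations. For every event $E$,
\begin{equation}\label{e:four}
\Eb\big[(\Qt[\ind_EH]-\Qt(E))^2\big]\le\Qt^{\otimes2}\big|\Eb[H\widetilde H]-1\big|+2\,\Qt\big|\Eb H-1\big| .
\end{equation}
Call the four configurations $\sigma^1,\dots,\sigma^4$. We have $|\Eb t_0|\le\m^{15/8}$, and $|\Eb t_0^j|\le\Eb t_0^2\le C\m^{7/4}$ for $j\ge2$. Hence
\[
\Eb[H\widetilde H]=e^{Y+O(n^2\m^{7/2})},\qquad Y=\sum_{\emptyset\ne S\subseteq\{1,2,3,4\}}Y_S,\qquad Y_S=\Eb\big[t_0^{|S|}\big]\sum_{x\in\Lambda_{4n}}\prod_{i\in S}\sigma^i_x .
\]
For each fixed real $p$, Lemma \ref{l:mom}(ii) gives $\Qt^{\otimes2}[e^{pY_S}]\le1+o(1)$. (For $|S|\ge3$, first condition on all but two of the configurations in $S$.) By H\"older's inequality the same bound holds for $Y$. Since $(e^Y-1)^2\le2\cosh2Y-2$, the first term on the right of \eqref{e:four} tends to zero. The second is handled in the same way. Taking for $E$ first $\Oc_n(0)$ and then the sure event shows that the first condition for goodness holds with probability tending to one, if $c_0$ is small.

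For the second condition, let $k^\pm$ be the value of $\av{\sigma_0}^\pm_{\Lambda_{2n},\xi}$ when $\xi_0$ is set to zero. It is the ratio of $\av{\sigma_0\prod_{x\ne0}(1+t_x\sigma_x)}^\pm_{\Lambda_{2n},0}$ and $\av{\prod_{x\ne0}(1+t_x\sigma_x)}^\pm_{\Lambda_{2n},0}$. As $t_0\to0$ in probability, Lemma \ref{l:mom}(iii) shows that $n^{1/8}(k^\pm-\av{\sigma_0}^\pm_{\Lambda_{2n},0})\to0$ in probability. Also $2\Delta_{2n}=(1+O(|t_0|))(k^+-k^-)$, by the identities in the previous proof. The claim now follows from \eqref{e:pure}. \qed

\section{The model in the plane}\label{s:plane}

We approximate $\mu^X_{\lambda,h}$ using the field $\xi^a=a^{7/8}\lambda\omega+a^{15/8}h$ with $\omega$ standard Gaussian. It satisfies (A2). Its parameter \eqref{e:m} is $\m_a=(1+o(1))am$, uniformly for bounded $h$.

\subsection{Proof of Theorem \ref{t:mass}}

(i) Let $\sigma,\sigma'$ be independent samples in the same field. Condition on both configurations outside disjoint boxes around $x_1,\dots,x_4$, as in the proof of Lemma \ref{l:mom}(i), and use \eqref{e:dss} in each box. For every field this gives
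\[
\Big|\Big\langle\prod_{i=1}^4(\sigma_{x_i}-\sigma'_{x_i})\Big\rangle_\xi\Big|\le C\prod_{i=1}^4d_i^{-1/8}.
\]
By the second bound in Lemma \ref{l:mom}(i), $(\Phi-\Phi')(f)$ has a bounded fourth moment under $\Eb[\mu^{\xi,a}\otimes\mu^{\xi,a}]$. These measures converge weakly by Theorem \ref{t:conv}. The averaged covariance is the expectation of $\frac12(\Phi-\Phi')(f)\,(\Phi-\Phi')(g)$, so it converges too. The claim follows by summing the bounds of Theorem \ref{t:lat}; the diagonal contributes $O(a^{7/4})$.

(ii) The supremum is unchanged if $F$ and $G$ are restricted to continuous functions of finitely many $\Phi(f_i)$. It is therefore a lower semicontinuous function of the measure. For $\mu^{\xi,a}$ and small $a$, \eqref{e:ratio} bounds it by $e^{2\tau_N}-1\le C\tau_N$, where $N=\lceil r/a\rceil+1$. Now apply \eqref{e:tau} and let $a\downarrow0$.

(iii) Let $M_a(u)=a^{-1/8}\Eb\av{\sigma_0}_\xi$ for the field with $h$ replaced by $u$. We use lattice units for vertices. By \eqref{e:dss}, $M_a$ is a uniform limit of finite volume quantities, so it is continuous. By symmetry $M_a(0)=0$.

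In any box $\Lambda_N$ containing $y\ne0$, \eqref{e:swap} gives $\av{\sigma_0;\sigma_y}^+_{\Lambda_N,\xi}\le4\Delta_{|y|-1}$. By Theorem \ref{t:lat}, the expectation of this bound is summable in $y$, locally uniformly in $u>0$. We may therefore differentiate in finite volume and let $N\to\infty$. For small $a$ and $0<u\le h$,
\[
M_a'(u)=a^{7/4}\sum_y\Eb\av{\sigma_0;\sigma_y}_\xi\asymp(a/\m_a)^{7/4}\asymp\frac1{\lambda^2+u^{14/15}} .
\]
Integrating gives $M_a(h)\asymp h/(\lambda^2+h^{14/15})$.

The mean of $\Phi^a(f)$ under $\Eb\mu^{\xi,a}$ is $M_a(h)\int f$. To pass to the limit, it suffices to bound the variance under this law. The quenched variance is bounded, by the proof of (i). By \eqref{e:dss} and \eqref{e:two}, $|\av{\Phi^a(f);\sigma_y}_\xi|\le C_fa^{1/8}$ for every field. The Gaussian Poincar\'e inequality and Theorem \ref{t:lat} then give
\[
\Var\av{\Phi^a(f)}_\xi\le\lambda^2a^{7/4}\sum_y\Eb\av{\Phi^a(f);\sigma_y}_\xi^2\le C_f\lambda^2a^{7/4}\cdot a^{1/8}\cdot a^{-1/8}\m_a^{-7/4}\le C_f .
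\]
This proves (iii). \qed

\subsection{Proof of Theorem \ref{t:iff}}

If the two limits exist, Theorem \ref{t:conv} gives the convergence, and Theorem \ref{t:mass}(i) shows that the limit is not almost surely a point mass.

Conversely, suppose that $\mu^{\xi,a}$ converges to such a limit, and let $\m_a$ be given by \eqref{e:m}. If $\m_a/a\to\infty$ along a subsequence, then along it Theorem \ref{t:lat} gives
\begin{equation}\label{e:deg}
\Eb\Var_{\mu^{\xi,a}}\Phi(f)\le C_f\,a^{7/4}\big(1+\m_a^{-7/4}\big)\to0\qquad\text{for every }f\in C_c^\infty .
\end{equation}
Two independent samples from the limit would then coincide, which is excluded. So $a^{-7/4}\Var t_0$ and $a^{-15/8}\Eb t_0$ are bounded. By Theorem \ref{t:conv}, each of their joint limit points $(\lambda^2,h)$ gives the same law for $\mu^X_{\lambda,h}$. It remains to show that this law determines $(\lambda,h)$.

Write $(\lambda,h)\approx(\lambda',h')$ if the two laws agree. This relation is preserved by each of the following operations, applied to both sides.
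\begin{itemize}
\item \emph{Reflection}, $(\lambda,h)\mapsto(\lambda,-h)$. This corresponds to $\Phi\mapsto-\Phi$.
\item \emph{Scaling}, $(\lambda,h)\mapsto(r^{7/8}\lambda,r^{15/8}h)$. This corresponds to $\Phi\mapsto r^{1/8}\Phi(r\,\cdot)$, as we see by applying Theorem \ref{t:conv} to the same lattice model with meshes $a$ and $a/r$.
\item \emph{Translation}, $(\lambda,h)\mapsto(\lambda,h+u)$.
\end{itemize}

To justify the last, let $g\in C_c^\infty$. Tilting $\mu^{\xi,a}$ by $e^{\Phi(g)}$ gives a lattice model that converges to $\mu^X_{\lambda,h+g}$. Now suppose that probability measures satisfy $\nu_a\Rightarrow\nu$, $\nu'_a\Rightarrow\nu'$ and $\nu_a'=c_ae^{\Phi(g)}\nu_a$. Testing against $F(\Phi)k(\Phi(g))$ with $k\in C_c(\Rb)$ shows that $c_a$ converges in $(0,\infty)$ and that $\nu'\propto e^{\Phi(g)}\nu$. By Skorokhod's representation theorem, the law of $\mu^X_{\lambda,h}$ therefore determines that of $\mu^X_{\lambda,h+g}$. Taking $g=u\varphi_R$ and letting $R\to\infty$, Lemma \ref{l:mix} shows that it determines the law of $\mu^X_{\lambda,h+u}$.

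By Theorem \ref{t:mass}(i), $\Eb\Var\Phi(f)$ is positive for non-zero $f\ge0$ and tends to zero as $m\to\infty$. So every equivalence class is bounded.

Now let $(\lambda,h)\approx(\lambda',h')$ and $d=h'-h$. Translation gives $(\lambda,u)\approx(\lambda',u+d)$ for all $u$, and reflection then gives $(\lambda,u)\approx(\lambda',u-d)$. Hence $(\lambda',0)\approx(\lambda',2jd)$ for all integers $j$, which forces $d=0$. Thus $(\lambda,0)\approx(\lambda',0)$, and by scaling $(r\lambda,0)\approx(r\lambda',0)$ for all $r>0$. If $\lambda\ne\lambda'$, this again produces an unbounded class. \qed

\subsection{Proof of Corollary \ref{c:mom}}

Put $\eps=a^{7/8}$, so that $a^{15/8}=\eps^{15/7}$. We have $|y-\tanh y|\le|y|\wedge|y|^3\le|y|^{15/7}$. If $\Eb|\omega_0|^{15/7}<\infty$, dominated convergence gives $\Eb\tanh(\eps\lambda(x)\omega_0)=o(\eps^{15/7})$, uniformly in $x$. If $\omega_0$ is symmetric, this expectation is zero. Adding $a^{15/8}h(x)$ to the argument adds $a^{15/8}(h(x)+o(1))$ to the mean. Dominated convergence also gives $\eps^{-2}\Var t_x=\lambda(x)^2+o(1)$. This proves (A2).

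For the last claim, take $p\vee2<p'<15/7$. Let $\omega_0$ have mean zero and variance one, be bounded below, and satisfy $\Pb(\omega_0>u)\asymp u^{-p'}$ for large $u$. Then
\[
-\Eb\tanh(\eps\omega_0)=\Eb[\eps\omega_0-\tanh(\eps\omega_0)]\ge c\eps^{p'}-C\eps^3 .
\]
So $\m_a/a\to\infty$, and \eqref{e:deg} applies. \qed

\appendix
\section{Moment bounds for the pure model}\label{s:mom}

We prove Lemma \ref{l:mom}. Part (i) adapts \cite[Lemmas 8.1 and 8.3]{CSZ}, and the treatment of the mean in (iii) follows \cite[Lemma 4.1]{CSZ}.

(i) The boxes $\Lambda_{\lfloor d_i/4\rfloor}(x_i)$ with $d_i\ge4$ lie in $V$, are disjoint and non-adjacent, and contain no other $x_j$. Conditioning on the spins outside them and using FKG and \eqref{e:pure} gives the first bound.

For the second, give each point of $U$ mass $n^{-2}$ and put $\kappa(x,y)=((|x-y|\vee1)/n)^{-q}$. Then
\[
(d_i/n)^{-q}\le(d(x_i)/n)^{-q}+\sum_{j\ne i}\kappa(x_i,x_j).
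\]
Expanding the product over $i$ gives $k^k$ terms. In each, every index points either to the boundary or to another index. An index to which nothing points can be summed out at a cost $C$, by \eqref{e:reg} or the summability of $\kappa$. When no such index remains, we are left with disjoint cycles. A cycle of length $j\ge2$ contributes $\operatorname{tr}\kappa^j\le\|\kappa\|_{HS}^j\le C^j$. This proves (i).

Let $\phi(I)=\av{\prod_{x\in I}\sigma_x}$. By (i), $\prod_i(d_i/n)^{-1/4}$ has norm at most $(Ck)^{k/(4q)}$ in $L^{4q}(U^k)$. Since $U$ has mass at most $9$, H\"older's inequality gives
\begin{equation}\label{e:psi}
\sum_{\emptyset\ne I\subseteq U}(yn^{-7/4})^{|I|}\phi(I)^2\le\psi_0(y):=\sum_{k\ge1}\frac{C^kk^{k/(4q)}}{k!}\,y^k,
\end{equation}
and this holds coefficient by coefficient. As $4q>1$, $\psi_0$ is entire.

For $V=\Lambda_n$, \eqref{e:psi} also holds for $\phi(I)=n^{1/8}\av{\sigma_0\prod_{x\in I}\sigma_x}\ind_{\{0\notin I\}}$. To see this, apply the first bound of (i) to the $k+1$ points, and the second to $V\setminus\{0\}$ with $q=\frac12$. The factor belonging to the origin is at most $1+\sum_j(|x_j|/n)^{-1/4}$, which has norm at most $C^k$ in $L^2$. Cauchy--Schwarz then gives \eqref{e:psi}.

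(iii) We have $z=\sum_I\phi(I)\prod_{x\in I}t_x$ and $\sum_{J\subseteq U}n^{-2|J|}\le e^9$. By Cauchy--Schwarz,
\begin{equation}\label{e:mean}
\Big(\sum_{J\ne\emptyset}|b|^{|J|}|\phi(J)|\Big)^2\le e^9\sum_{J\ne\emptyset}(b^2n^2)^{|J|}\phi(J)^2\le e^9\psi_0(w).
\end{equation}
Expanding in the centred variables $t_x-b$, we get in the same way
\begin{align*}
\Var z&=\sum_{I\ne\emptyset}s^{2|I|}\Big(\sum_{J\subseteq U\setminus I}b^{|J|}\phi(I\cup J)\Big)^2\\
&\le e^9\sum_{I}\big((s^2+b^2n^2)^{|I|}-(b^2n^2)^{|I|}\big)\phi(I)^2\le e^9\big(\psi_0(u+w)-\psi_0(w)\big).
\end{align*}
So we can take $\psi=e^9\psi_0$.

(ii) Write $e^{g\sigma}=\cosh g\,(1+\sigma\tanh g)$ and expand. By \eqref{e:mean},
\[
\av{e^{\sum g_x\sigma_x}}\le e^{9B^2}\big(1+\psi(B^2)^{1/2}\big).
\]
A doubly substochastic matrix is a convex combination of partial permutation matrices. By convexity we may therefore assume that $J$ has at most one non-zero entry in each row and column, equal to $\pm Bn^{-7/4}$. The same expansion, Cauchy--Schwarz and \eqref{e:psi} then bound the second expectation by $e^{9B^2}(1+\psi_0(B))$. \qed

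\section{Tortuosity}\label{s:tort}

We prove Lemma \ref{l:tort}. It is a weak form of the result of \cite{AB}, and we derive it from the standard martingale proof that a Lipschitz curve is nearly straight at some scale. Rescale so that $L=1$ and the mesh is at most $\delta$. Let $K$ be a large integer, to be chosen, and put
\[
J=\lceil800KM^2\rceil^2,\qquad\delta=\tfrac1{100}K^{-J-1}.
\]

\emph{Many straight pieces.} Parametrise a curve as in the lemma by an $M$-Lipschitz map $\gamma:[0,1]\to\Rb^2$. Let $g_j$ be obtained by averaging $\gamma'$ over consecutive intervals of length $K^{-j}$. The increments $g_{j+1}-g_j$ are orthogonal in $L^2$, so $\|g_{j+1}-g_j\|_{L^1}\le M/\sqrt J$ for some $1\le j\le J$. Put $n=K^j$ and $w=1/(100nK)\ge\delta$.

Call one of the $n$ intervals $I$ of length $1/n$ \emph{straight} if
\[
|g_j|_2\ge\tfrac14\text{ on }I\qquad\text{and}\qquad\int_I|g_{j+1}-g_j|_2\le w .
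\]
Project the chords of $\gamma$ over the $n$ intervals onto the line through $\gamma(0)$ and $\gamma(1)$. The projections cover a segment of length $\frac12$. The chords that fail the first condition have total length at most $\frac14$. At most $M/(w\sqrt J)\le n/(8M)$ intervals fail the second, and their chords have total length at most $\frac18$. So the projections of the straight chords cover a length of at least $\frac18$.

Take a maximal family of straight intervals whose chords have starting points at least $10M/n$ apart. Every straight chord lies within $11M/n$ of one of these points. The family therefore has at least $n/(176M)$ members.

\emph{Crossed annuli.} For each member, round the endpoints of its chord to points $y',y''\in w\Zb^2$, and let $y_k=y'+\frac kK(y''-y')$ for $1\le k\le K$. By straightness, these points are at least $23w$ apart and each is within $2w$ of the curve. Each is therefore within $3w$ of $\Sc$, and so the annulus $\{4w<|x-y_k|\le7w\}$ is crossed by $\Dc$.

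Over the whole family, these annuli lie in $\Ab_L$ and are at least $3w$ apart. By \eqref{e:swap} and Lemma \ref{l:mix}, a given annulus of this shape is crossed with conditional probability at most $1-c$, whatever the field and the configuration outside it.

\emph{Union bound.} Fix $j$. There are at most $Cn^29^n$ possibilities for the sequence of squares of a grid of mesh $M/n$ that contain the points $\gamma(i/n)$. There are at most $2^n$ choices of the family, and then at most $(CMK)^4$ choices of $(y',y'')$ for each member. Take $K$ so large that
\[
\big((CMK)^4(1-c)^K\big)^{1/(176M)}\le\tfrac1{36}.
\]
The probability in the lemma is then at most $\sum_{n\ge K}Cn^218^n36^{-n}$, which is at most $\eps$ when $K$ is large. \qed

\begin{thebibliography}{99}
\bibitem{AB} M.~Aizenman and A.~Burchard. H\"older regularity and dimension bounds for random curves. \emph{Duke Math. J.} 99 (1999).
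\bibitem{AHP} M.~Aizenman, M.~Harel and R.~Peled. Exponential decay of correlations in the 2D random field Ising model. \emph{J. Stat. Phys.} 180 (2020).
\bibitem{AW} M.~Aizenman and J.~Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130 (1990).
\bibitem{Bo} V.~I.~Bogachev. \emph{Gaussian Measures}. American Mathematical Society, 1998.
\bibitem{BS} A.~Bowditch and R.~Sun. The two-dimensional continuum random field Ising model. \emph{Ann. Probab.} 50 (2022). arXiv:2008.12158.
\bibitem{CGN14} F.~Camia, C.~Garban and C.~M.~Newman. The Ising magnetization exponent on $\Zb^2$ is $1/15$. \emph{Probab. Theory Related Fields} 160 (2014).
\bibitem{CGN15} F.~Camia, C.~Garban and C.~M.~Newman. Planar Ising magnetization field I. Uniqueness of the critical scaling limit. \emph{Ann. Probab.} 43 (2015).
\bibitem{CGN16} F.~Camia, C.~Garban and C.~M.~Newman. Planar Ising magnetization field II. Properties of the critical and near-critical scaling limits. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 52 (2016).
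\bibitem{CJN} F.~Camia, J.~Jiang and C.~M.~Newman. Exponential decay for the near-critical scaling limit of the planar Ising model. \emph{Comm. Pure Appl. Math.} 73 (2020).
\bibitem{CSZ} F.~Caravenna, R.~Sun and N.~Zygouras. Polynomial chaos and scaling limits of disordered systems. \emph{J. Eur. Math. Soc.} 19 (2017).
\bibitem{CHI} D.~Chelkak, C.~Hongler and K.~Izyurov. Conformal invariance of spin correlations in the planar Ising model. \emph{Ann. of Math.} 181 (2015).
\bibitem{DHX} J.~Ding, F.~Huang and A.~Xia. A phase transition and critical phenomenon for the two-dimensional random field Ising model. arXiv:2310.12141.
\bibitem{DSS} J.~Ding, J.~Song and R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186 (2023).
\bibitem{DX} J.~Ding and J.~Xia. Exponential decay of correlations in the two-dimensional random field Ising model. \emph{Invent. Math.} 224 (2021).
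\bibitem{DHN} H.~Duminil-Copin, C.~Hongler and P.~Nolin. Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model. \emph{Comm. Pure Appl. Math.} 64 (2011).
\bibitem{FM} M.~Furlan and J.-C.~Mourrat. A tightness criterion for random fields, with application to the Ising model. \emph{Electron. J. Probab.} 22 (2017).
\bibitem{Go} G.~Gomez. Disordered systems and (subcritical) polynomial chaos with heavy-tail disorder. arXiv:2602.04429.
\bibitem{HPX} F.~Huang, L.~Papon and A.~Xia. Scaling limits of the single-curve interface and outermost loops in the planar random field Ising model. arXiv:2606.13147.
\bibitem{IM} Y.~Imry and S.-K.~Ma. Random-field instability of the ordered state of continuous symmetry. \emph{Phys. Rev. Lett.} 35 (1975).
\bibitem{KT} L.~K\"ohler-Schindler and V.~Tassion. Crossing probabilities for planar percolation. \emph{Duke Math. J.} 172 (2023).
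\bibitem{LSS} T.~M.~Liggett, R.~H.~Schonmann and A.~M.~Stacey. Domination by product measures. \emph{Ann. Probab.} 25 (1997).
\bibitem{Sh} A.~Shamov. On Gaussian multiplicative chaos. \emph{J. Funct. Anal.} 270 (2016).
\end{thebibliography}

\end{document}
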